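# A prime number theorem for typical area-preserving flows on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a smooth area-preserving flow on $\mathbb T^2$ with non-degenerate fixed points and frequency in an explicit set of full measure. We prove that every non-periodic orbit has the same asymptotic distribution at prime times as at all times. Such flows are typically mixing on their minimal component. We also construct a uniquely ergodic mixing homeomorphism all of whose orbits equidistribute along the primes, which solves a problem of Kanigowski. The same method gives a prime number theorem for almost every exchange of three intervals, and treats Kochergin flows of small exponent.

## 1. Introduction

For a map $T$, or the time-one map $T$ of a flow $(T_t)$, put
$$\mathcal P_X\psi(z)=\frac1X\sum_{p\le X}\psi(T^pz)\log p .$$
The system satisfies a *prime number theorem* (PNT) if these averages converge for every continuous $\psi$ and **every** point $z$. Almost everywhere convergence always holds, by Bourgain and Wierdl [Bo1, Wi].

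### Previous results

A PNT is known for rotations (Vinogradov), nilsystems [GT], various digital and automatic systems [MR, Mü, DMS], and uniquely ergodic analytic skew products [KLR]. It is also known for special families of finite-rank systems and interval exchanges [Bo2, FM]. Kanigowski [Ka] proved a PNT for some weakly mixing, non-mixing Liouville flows.

For mixing systems the results are partial.

- For Kochergin flows with frequency in a residual set of Liouville numbers, Kanigowski [Ka] proved (1) below along a subsequence of $X$. He posed the problem of finding any mixing system that satisfies a PNT.
- For horocycle flows one has non-concentration at primes [SU] and equidistribution at products of two primes [FKR].
- For typical Arnold flows with one saddle, Möbius orthogonality is known [KLU].

Möbius orthogonality is also known for almost every exchange of three intervals [CE]. It does not imply a PNT.

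### New results

Let $\mathcal D$ be the set of $\alpha$ for which there are $A,c>0$ with
$$\|k\alpha\|\ge c\,k^{-1}(\log 2k)^{-A}\qquad(k\ge1).$$
This set has full measure and is $GL_2(\mathbb Z)$-invariant.

An *Arnold flow* is a smooth flow on $\mathbb T^2$ that preserves a smooth area form, has a nonempty set of fixed points, all non-degenerate, and has irrational frequency. The frequency is the ratio of the periods of the associated closed 1-form. Such a flow has one minimal component $\mathcal E$, which we take to be closed [Ar]. Let $\mu$ be normalized area on $\mathcal E$. Typically $\mu$ is mixing [KS].

**Theorem A.** *Let $(T_t)$ be an Arnold flow with frequency in $\mathcal D$, and let $\psi\in C(\mathbb T^2)$. For every non-periodic point $z$,*
$$\mathcal P_X\psi(z)-\frac1X\int_0^X\psi(T_tz)\,dt\longrightarrow0\qquad(X\to\infty).\tag{1}$$
*The convergence is uniform on $\mathcal E$. Moreover, $\mathcal P_X\psi(z)\to\int\psi\,d\mu$ for all $z\in\mathcal E$ outside a set of Hausdorff dimension one.*

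The comparison form (1) is unavoidable. Both the $\mu$-generic points and the points converging to a saddle are dense in $\mathcal E$, so the ordinary time averages already diverge on a residual set. The next theorem has no such exceptions and solves Kanigowski's problem.

**Theorem B.** *There is a minimal, uniquely ergodic homeomorphism of $\mathbb T^2$, mixing for its invariant measure $\mu$, such that $\mathcal P_X\psi\to\int\psi\,d\mu$ uniformly for every continuous $\psi$.*

Now multiply the linear vector field of frequency $\alpha$ by a $C^1$ function $V\ge0$ that has one zero and is smooth elsewhere. We call the result a *Kochergin flow of exponent* $\gamma\in(0,1)$ if its return time to a transversal circle satisfies $f^{(j)}(y)\asymp_j|y|^{-j-\gamma}$ near its singular point $y=0$, for all even $j\ge2$. An example is $V=\mathrm{dist}^{1+\gamma}$ near the zero, which gives a mixing flow [Ko].

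**Theorem C.** *There is an absolute $\gamma_0>0$ such that (1) holds uniformly on $\mathbb T^2$ for every Kochergin flow with $\alpha\in\mathcal D$ and $\gamma<\gamma_0$.*

**Theorem D.** *For almost every irreducible exchange of three intervals of $[0,1)$, and every $\psi\in C([0,1])$, we have $\mathcal P_X\psi\to\int_0^1\psi$ uniformly.*

The constant $\gamma_0$ is very small. Larger exponents, which the subsequence theorem of [Ka] allows, and flows of higher genus are not treated here.

### Method

We split the return-time cocycle into a bounded number of frequency ranges. This expresses an observable through products of almost periodic sequences. Repeated use of Cauchy–Schwarz removes all factors but one, and bounds the sums of types I and II by a Gowers norm of $e(\xi S_Nf)$. Only *pairwise* independence of the factors is needed. These Gowers norms are almost multiplicative across scales, and the singularities of $f$ give a gain at each scale.

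Removing ranges of digits by differencing is an idea of Mauduit and Rivat [MR]. Iterating it to reach a Gowers norm is due to Spiegelhofer [Sp], and was adapted to the Zeckendorf expansion in [DMS]. From analytic number theory we use the prime number theorem, Vaughan's identity, the large sieve and van der Corput's second derivative test [IK].

## 2. The main estimate

Write $e(t)=e^{2\pi it}$. Let $\|\cdot\|$ denote distance to the integer lattice, with the maximum norm on vectors. Fix $\alpha\in\mathcal D\cap(0,1)$ and put
$$S_Nf(y)=\sum_{0\le i<N}f(y+i\alpha),\qquad S_{-N}f(y)=-S_Nf(y-N\alpha).$$
A *denominator* is the denominator of a convergent of $\alpha$. Consecutive denominators satisfy $q'\ll q(\log2q)^A$, so the Denjoy–Koksma inequality gives
$$\Big|S_Nh(y)-N\int h\Big|\ll \operatorname{Var}(h)(\log2N)^{A+1}.\tag{2}$$

The Gowers norms on a torus are defined by $\|G\|_{U^1}=|\int G|$ and
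$$\|G\|_{U^{r+1}}^{2^{r+1}}=\iint\|G(\cdot+u)\overline{G(\cdot+u')}\|_{U^r}^{2^r}\,du\,du'.$$
They increase with $r$. On 1-bounded functions, $G\mapsto\|G\|_{U^r}^{2^r}$ is $2^r$-Lipschitz in $L^1$. Set
$$s=2\cdot10^6+1,\qquad c_0=2^{-s-2},\qquad \mathcal U_\xi(N)=\|e(\xi S_Nf)\|_{U^s(\mathbb T)}^{2^s}.$$
Note that $\mathcal U_\xi(-N)=\mathcal U_\xi(N)\in[0,1]$.

Let $f\ge0$ be integrable, with $\tau=\int f>0$. Let $Z\subset\mathbb T$ be finite, possibly empty, and put $\rho(y)=\operatorname{dist}(y,Z)$. For $\gamma\ge0$ and $\xi_0>0$ we use a regularity condition and a non-degeneracy condition.

**(R)** For every $R\ge2$ there is a real function $f_R$ such that
$$\operatorname{Var}f_R+R\|f-f_R\|_1\ll R^\gamma\log R,$$
and $|f-f_R|\le1/R$ wherever $\rho\ge1/R$.

**(N)** If $\gamma=0$: there is $c>0$ such that, for all large $Y$, the interval $[Y,Y\exp((\log Y)^{1/3})]$ contains a denominator $q$ with
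$$\mathcal U_\xi(q)\le1-c\xi^2\qquad(1/\log q\le|\xi|\le\xi_0).$$
If $\gamma>0$: for $N\ge2$ and $1/\log N\le|\xi|\le\xi_0$, we have $\mathcal U_\xi(N)\ll N^{-\gamma/(4s+4)}$.

A *regular segment* is a sequence $t_N=t_0+S_Nf(x)$, $0\le N\le m$, contained in $[0,X]$, with $m\le X$ and $\rho(x+N\alpha)\ge X^{-2}$ for $0\le N<m$. With $\Lambda$ the von Mangoldt function, put
$$\Lambda_\chi(t)=\sum_{n\ge1}\Lambda(n)\chi(n-t).$$

**Theorem 2.1.** *There is an absolute $\gamma_0>0$ with the following property. Suppose (R) and (N) hold with $0\le\gamma<\gamma_0$. Let $\phi$ be Lipschitz on $\mathbb T$, and let $\hat\chi$ be smooth and supported in $[-\xi_0,\xi_0]$. Then, uniformly over regular segments, $t_m-t_0=m\tau+o(X)$ and*
$$\sum_{0\le N<m}\phi(x+N\alpha)\Lambda_\chi(t_N)=m\int\phi\int\chi+o(X).\tag{3}$$

Sections 3–6 prove this theorem. Throughout, $X$ is large, and implied constants are independent of $X$, $\xi$ and the segment. Set
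$$P=X^{10^{-6}},\qquad B=X^{2\gamma}(\log X)^{A+3},\qquad L=(\log X)^{1/8},\qquad f_*=f_{X^2}.$$
We require $\gamma_0\le10^{-8}c_0$, so that $B^{30/c_0}\le P$. We have
$$\operatorname{Var}f_*\le B,\qquad \|f-f_*\|_1\le BX^{-2},\qquad \|j\alpha\|\ge\frac1{B|j|}\quad(0<|j|\le X^2).$$
The assertion about $t_m-t_0$ follows from (2) applied to $f_*$.

## 3. Products of almost periodic sequences along the primes

A sequence $a:\mathbb Z\to\mathbb C$ is *controlled by* $\beta\in\mathbb R^2$ if $|a|\le1$ and $|a(n+h)-a(n)|\ll P^3\|h\beta\|$ for all $n,h$. We say that $\beta$ is *$H$-free from* $\beta'$ if
$$\|k\cdot\beta+l\cdot\beta'\|\ge X^{-2/5}\qquad(k,l\in\mathbb Z^2,\ k\ne0,\ |k|,|l|\le H^3).$$

**Lemma 3.1.** *Let $P\le H\le P^{53}$, and let $\beta$ be $H$-free from $\beta'$. For every $u\in\mathbb T^2$ there is an integer $h=h(u)$ with*
$$|h|\le X^{9/20},\qquad \|h\beta-u\|\le1/H,\qquad\|h\beta'\|\le1/H.$$

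*Proof.* Put $j=\lfloor H^3\rfloor$ and $h_0=\lfloor X^{9/20}\rfloor$. Let $\Phi(z)=C\cos^{2j}(\pi z_1)\cos^{2j}(\pi z_2)$ have integral one. Then $C\le(2j+1)^2$, and $\Phi$ has degree $j$ and Fourier coefficients in $[0,1]$. Expand both copies of $\Phi$ in
$$\frac1{h_0}\sum_{|h|<h_0}\Big(1-\frac{|h|}{h_0}\Big)\Phi(h\beta-u)\Phi(h\beta'),$$
with frequencies $k$ and $l$ respectively. By positivity of the Fejér kernel, the terms with $k=0$ total at least 1. There are $O(P^{636})$ other terms, each of modulus at most $(2h_0X^{-2/5})^{-2}\le X^{-1/10}$. So the expression is at least $1/2$. If no suitable $h$ existed, it would be at most $C^2\cos^{2j}(\pi/H)\le C^2e^{-H}<1/2$. ∎

For an interval $I$ of at most $K$ integers, where $K\ge X^{1/2}$, write $\langle a\rangle=K^{-1}\sum_{n\in I}a(n)$. Let $a,b$ be 1-bounded. Let $h$ be a random integer such that $|h|\le X^{9/20}$ and $|b(n+h)-b(n)|\ll1/P$ for all $n$. Shifting $n$ by $h$ and applying Cauchy–Schwarz gives
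$$|\langle ab\rangle|^2\le\mathbb E\,\big\langle a(n+h)\overline{a(n+h')}\big\rangle+O(1/P).\tag{4}$$
Here and below, a primed random variable is an independent copy.

**Lemma 3.2.** *Let $G$ be 1-bounded and $O(P^5)$-Lipschitz on $\mathbb T^2$. Let $r<s$, and let $a_i$ be controlled by $\beta_i$ for $1\le i\le r$. If $\beta$ is $P^6$-free from $0$ and from each $\beta_i$, then*
$$\Big|\Big\langle G(n\beta)\prod_{i\le r}a_i(n)\Big\rangle\Big|\le\|G\|_{U^{r+1}}+O(P^{-2^{-r}}).$$

*Proof.* Let $u$ be uniform on $\mathbb T^2$. If $r=0$, shift $n$ by the integer $h(u)$ of Lemma 3.1 and average over $u$. This gives $\langle G(n\beta)\rangle=(|I|/K)\int G+O(1/P)$.

If $r\ge1$, take $h(u)$ for the pair $\beta,\beta_r$ and apply (4) with $b=a_r$. Up to $O(1/P)$, the function $G$ is replaced by $G(\cdot+u)\overline{G(\cdot+u')}$. For $i<r$, the sequence $a_i(n+h)\overline{a_i(n+h')}$ is still controlled by $\beta_i$. By induction and Hölder's inequality, the square of our average has modulus at most
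$$\mathbb E\|G(\cdot+u)\overline{G(\cdot+u')}\|_{U^r}+O(P^{-2^{1-r}})\le\|G\|_{U^{r+1}}^2+O(P^{-2^{1-r}}).\qquad∎$$

**Proposition 3.3.** *Let $F(n)=G(n\theta)\prod_ia_i(n)$. Here $G$ is 1-bounded and $P^{52}$-Lipschitz on $\mathbb T^2$, there are at most $10^6$ factors $a_i$, and $a_i$ is controlled by $\theta_i$. Suppose that, for all integers $1\le b\le P^{2000}$ and all $i$,*

(a) *$\|b\,k\cdot\theta\|\ge X^{-1/3}$ when $0<|k|\le P^{159}$;*

(b) *$\|b(k\cdot\theta+l\cdot\theta_i)\|\ge X^{-1/3}$ when $0<|k|\le P^{18}$ and $|l|\le P^{18}$.*

*Let $u$ be a finitely valued random element of $\mathbb T^2$. Suppose there are 1-bounded, $P^5$-Lipschitz functions $G_{u,u'}$ with*
$$G(\cdot+u)\overline{G(\cdot+u')}=G_{u,u'}+O(P^{-1/2}).$$
*Put $\Theta=\mathbb E\|G_{u,u'}\|_{U^s}^{2^s}+P^{-1/3}$. Then, for every interval $I\subset[1,2X]$,*
$$\sum_{n\in I}\Lambda(n)F(n)\ll X(\log X)^3\,\Theta^{c_0}.$$

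*Proof.* Call a pair $(d,d')$ *good* if $d\theta$ is $P^{53}$-free from $d'\theta$, and $P^6$-free from every $d\theta_i$ and every $d'\theta_i$. We claim that for a good pair
$$\langle F(dn)\overline{F(d'n)}\rangle\ll\Theta^{2c_0}.\tag{5}$$
Take $h(u)$ from Lemma 3.1 for $d\theta,d'\theta$ and $H=P^{53}$, where $u$ has the given distribution. Apply (4) with $b(n)=\overline{G(nd'\theta)}$. This removes that factor and replaces $G(nd\theta)$ by $G_{u,u'}(nd\theta)$, with error $O(P^{-1/2})$. At most $s-1$ other factors remain, controlled by the $d\theta_i$ and $d'\theta_i$. Lemma 3.2 and Hölder's inequality give (5).

By (a) and (b), the same argument without the $d'$ factors gives
$$\langle F(dn)\rangle\ll\Theta^{2c_0}\qquad(1\le d\le P^{2000}).\tag{6}$$

Fix $d'$. If $(d,d')$ is not good, then $d$ satisfies one of $O(P^{636})$ inequalities $\|d\omega+c\|<X^{-2/5}$, where $\omega$ is a frequency from (a) or (b). Two solutions of one such inequality differ by more than $P^{2000}$. So for $M\ge P^{1000}$, all but a proportion $O(1/P)$ of the pairs in $(M,2M]^2$ are good.

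Apply Vaughan's identity with both cutoffs equal to $P^{1000}$. By (6) and partial summation, the type I sums contribute $O(X(\log X)^2\Theta^{2c_0})$. The type II part splits into $O(\log X)$ sums
$$\sum_{M<d\le2M}\ \sum_{n:\,dn\in I}\lambda_d\lambda'_nF(dn),\qquad P^{1000}\le M\le(2X)^{1/2},$$
with coefficients $O(\log X)$. Apply Cauchy–Schwarz in $n$. Use (5) with $K=2X/M$ for the good pairs, and the trivial bound for the others. Each sum is then $O(X(\log X)^2\Theta^{c_0})$. ∎

## 4. Gowers norms multiply across scales

**Lemma 4.1.** *For integers $|a|,|b|\le X/2$, a denominator $q$, and $|\xi|\le\xi_0$,*
$$\mathcal U_\xi(a+b)=\mathcal U_\xi(a)\,\mathcal U_\xi(b)+O\big(B(|a|/q+q\|b\alpha\|+1/X)\big).$$

*Proof.* We may assume $|a|\le q$. Replacing $f$ by $f_*$ costs $O(B/X)$. On $\mathbb T^{s+1}$ define
$$V_a(y,h)=e\Big(\xi\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}S_af_*(y+\omega\cdot h)\Big),$$
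whose integral is $\|e(\xi S_af_*)\|_{U^s}^{2^s}$. We have $S_{a+b}f_*=S_bf_*+S_af_*(\cdot+b\alpha)$ and $\operatorname{Var}S_af_*\le B|a|$. Therefore
$$\int V_{a+b}=\int V_aV_b+O(B|a|\|b\alpha\|),\qquad \|V_a(\cdot+v)-V_a\|_1\ll B|a|\|v\|.$$

Let $\mathbf i$ be uniform in $\{0,\dots,q-1\}^{s+1}$. The identity
$$S_bf_*(y+i\alpha)-S_bf_*(y)=S_if_*(y+b\alpha)-S_if_*(y)$$
gives $\|V_b(\cdot+\mathbf i\alpha)-V_b\|_1\ll Bq\|b\alpha\|$. Hence
$$\int V_aV_b=\int V_b\,\mathbb EV_a(\cdot+\mathbf i\alpha)+O(Bq\|b\alpha\|).$$
The points $\mathbf i\alpha$ correspond bijectively to the points of the grid of mesh $1/q$, with displacement at most $1/q$. So $\mathbb EV_a(\cdot+\mathbf i\alpha)$ is within $O(B|a|/q)$ of $\int V_a$ in $L^1$. ∎

**Lemma 4.2.** *Let $X^{1/10}\le Q\le X^{1/4}$. There is a random integer $\nu$ with $|\nu|\le QP$ and $\|\nu\alpha\|\le P/Q$ such that*
$$\mathbb E\,\mathcal U_\xi(\nu-\nu')\ll B^{-10/c_0}\qquad(1/L\le|\xi|\le\xi_0).$$

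*Proof.* Choose parameters as follows:

- if $\gamma=0$, take $J=\lfloor\sqrt{\log X}\rfloor$ and $D=2$;
- if $\gamma>0$, take $J=1200(s+1)/c_0$ and $D=\lceil X^\gamma\rceil$.

Put $W=P^{1/(10J)}$. For $1\le i\le2J$ choose a denominator $r_i\in[QW^{2i},QW^{2i+1}]$. When $\gamma=0$, choose one supplied by (N). Let $\nu=\sum_{j\le J}a_jr_{2j}$, where the $a_j$ are independent and uniform in $\{1,\dots,D\}$. The stated bounds on $|\nu|$ and $\|\nu\alpha\|$ hold.

Apply Lemma 4.1 repeatedly, using $q=r_{2j-1}$ to split off the $j$-th term. This gives
$$\mathbb E\,\mathcal U_\xi(\nu-\nu')=\prod_{j\le J}\mathbb E\,\mathcal U_\xi\big((a_j-a_j')r_{2j}\big)+O(JBD/W).$$
If $\gamma=0$, each factor is at most $1-c/(2L^2)$. Both terms are then $O(\exp(-c'(\log X)^{1/4}))$, while $B$ is a power of $\log X$.

If $\gamma>0$, each factor is $O(X^{-\gamma/(40s+40)})$, so the product is $O(X^{-30\gamma/c_0})$. Since $J$ is an absolute constant, the error term obeys the same bound once $\gamma_0$ is small enough. Finally, $B\le X^{3\gamma}$. ∎

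## 5. High frequencies

Fix $\zeta\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$. Write $\chi=\chi_0+\chi_1$, where $\hat\chi_0(\xi)=\hat\chi(\xi)\zeta(L\xi)$. Integration by parts gives
$$|\chi_0(t)|+L|\chi_0'(t)|\ll L^{-1}(1+|t|/L)^{-3}.\tag{7}$$
Since $\chi$ is a Schwartz function, $\Lambda_{\chi_1}$ is $O(\log X)$-Lipschitz on $[-2X,2X]$.

**Proposition 5.1.** *On every regular segment,*
$$\sum_{N<m}\phi(x+N\alpha)\Lambda_{\chi_1}(t_N)\ll X/B.$$

*Proof.* **Step 1: a truncated cohomological equation.** Let $f^\flat$ be the Fejér mean of $f_*$ of order $\lfloor X\rfloor$. Then $\|f-f^\flat\|_1\ll B^2/X$. Write
$$f^\flat-\int f_*=g(\cdot+\alpha)-g,$$
where $g$ is real and has frequencies $0<|k|<X$. Its coefficients satisfy $|\hat g(k)|\le B/(|k|\|k\alpha\|)$.

For $K\le|k|<2K$, the points $k\alpha$ are separated from each other and from $0$ by $\gg K^{-1}(\log X)^{-A}$. Summing over dyadic $K$ gives $\sum|\hat g(k)|\le B^2$. Let $g^*$ be the part of $g$ with frequencies in
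$$\Sigma=\{k:\ 0<|k|<X,\ |k|\|k\alpha\|\le P\}.$$
Every omitted coefficient has modulus at most $B/P$, so
$$\|g-g^*\|_2^2\le B^3/P.\tag{8}$$

**Step 2: approximation along the given orbit.** The points $x+N\alpha$, $0\le N<m$, are $1/(BX)$-separated. Hence
$$\sum_{N<m}|f_*(x+N\alpha+t)-f_*(x+N\alpha)|\ll B(1+BX\|t\|).$$
Integrating against the Fejér kernel gives $\sum_{N<m}|f_*-f^\flat|(x+N\alpha)\ll B^3$. As the segment is regular, the sequence $t_N-N\tau-g(x+N\alpha)$ has total variation $O(B^3)$. Split $[0,m)$ into $O(B^5)$ intervals $\mathcal J$, on each of which this sequence is within $B^{-2}$ of a constant $\kappa=\kappa_{\mathcal J}$.

The large sieve, (8) and Cauchy–Schwarz give
$$\sum_{N<m}|g-g^*|(x+N\alpha)\ll XB^2P^{-1/2}.$$
So we may replace $t_N$ by $t_N^*=\kappa+N\tau+g^*(x+N\alpha)$, at a total cost $O(X/B)$. It remains to show, for each $\mathcal J=[N_0,N_1]$, that
$$\sum_{N\in\mathcal J}\sum_n\Lambda(n)\phi(x+N\alpha)\chi_1(n-t_N^*)\ll|\mathcal J|/B+X/B^6.\tag{9}$$

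**Step 3: Fourier inversion.** Let $k^*$ be the integer nearest to $k\alpha$, and put $\epsilon(k)=k\alpha-k^*$. Let $g_0$ be the part of $g^*$ with $|k|<P^2$. For real $v$ define
$$g_1(v)=\sum_{k\in\Sigma,\ |k|\ge P^2}\hat g(k)\,e(kx+v\epsilon(k)).$$
Then $|g_1'|\ll B^2/P$. With $v_n=(n-\kappa)/\tau$, we have
$$n-t_N^*=\tau(v_n-N)-g_0(x+N\alpha)-g_1(N).$$

Let $w$ be the 1-Lipschitz function equal to 1 on $[-B^3,B^3]$ and to 0 outside $[-B^3-1,B^3+1]$. We make three changes in (9).

1. Insert the factor $w(v_n-N)$. By (7) and $|g^*|\le B^2$, this costs $O(|\mathcal J|/B)$.
2. Replace $g_1(N)$ by $g_1(v_n)$. This costs $O(|\mathcal J|B^9/P)$.
3. Replace the condition $N\in\mathcal J$ by $v_n\in[N_0,N_1]$. This costs $O(B^7)$.

For some interval $I\subset[1,2X]$, the sum becomes
$$\int\hat\chi_1(\xi)\sum_{n\in I}\Lambda(n)E_\xi(v_n)\,e(-\xi g_1(v_n))\,d\xi,\tag{10}$$
where
$$E_\xi(v)=\sum_{N\in\mathbb Z}w(v-N)\phi(x+N\alpha)\,e\big(\xi\tau(v-N)-\xi g_0(x+N\alpha)\big).$$
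Fix $\xi$ with $1/L\le|\xi|\le\xi_0$. Clearly $E_\xi\ll B^3$. Shifting $N$ by the integer nearest to $\eta$ shows that
$$|E_\xi(v+\eta)-E_\xi(v)|\ll B^5P^2\max(\|\eta\|,\|\eta\alpha\|).$$
Thus $a_0(n)=E_\xi(v_n)/(CB^3)$ is controlled by $\theta_0=(1,\alpha)/\tau$, for a suitable constant $C$.

**Step 4: factorization.** For $P^2\le Y\le X$, let $q\le Y<q'$ be consecutive denominators, and put $\theta(Y)=(\epsilon(q),\epsilon(q'))/\tau$. Then $q'\le BY$, $q\ge Y/B$ and $|\epsilon(q)|,|\epsilon(q')|<1/Y$. The vectors $(q,q^*)$ and $(q',q'^*)$ form a basis of $\mathbb Z^2$. The Diophantine condition therefore gives
$$P^{-j-1}/Y\le|l\cdot\theta(Y)|\le P^{j+1}/Y\qquad(0<|l|\le P^j,\ j\le159).\tag{11}$$

Write $(k,k^*)=b_k(q,q^*)+b_k'(q',q'^*)$. By Cramer's rule,
$$|b_k|,|b'_k|\le|k|/Y+BY\|k\alpha\|.$$
For a symmetric set $S\subset\Sigma$, define the real function
$$\Gamma_S(z)=\sum_{k\in S}\hat g(k)\,e(b_kz_1+b'_kz_2).$$
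If $P^{-j}\le|k|/Y\le P^j$ on $S$, then $\Gamma_S$ is $O(B^3P^{j+1})$-Lipschitz. The terms of $g_1(v_n)$ with $k\in S$ sum to $\Gamma_S(z_Y+n\theta(Y))$, where $z_Y=(qx,q'x)-\kappa\theta(Y)$.

In Step 5 we choose $Q\in\{X^{0.1},X^{0.15},X^{0.2},X^{0.25}\}$. Each candidate is an integer power of $P$. With $Y=Q$, put
$$S=\{k\in\Sigma:\ QP^{-50}\le|k|<QP^{50}\},\qquad\theta=\theta(Q),\qquad G(z)=e(-\xi\Gamma_S(z_Q+z)).$$
Then $G$ is $P^{52}$-Lipschitz. Divide the other frequencies of $g_1$ into the ranges $P^i\le|k|<P^{i+1}$. Each range contributes to $e(-\xi g_1(v_n))$ a factor $a_i(n)$ controlled by $\theta_i=\theta(P^i)$. The inner sum of (10) is thus $CB^3\sum_{n\in I}\Lambda(n)F(n)$, with $F$ of the form in Proposition 3.3.

**Step 5: avoiding resonances.** Put $H=P^{5000}$. For $v\in\mathbb Z^3$ let $\lambda(v)=v_1+(v_2+v_3\alpha)/\tau$. We claim that one of the four candidates $Q$ satisfies
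$$|\lambda(v)|\notin[1/(HQ),H/Q]\qquad\text{for all }|v|\le H.\tag{12}$$
Otherwise, take a violating vector for each candidate, in increasing order of $Q$. These four vectors satisfy a nontrivial integer relation with coefficients of modulus at most $6H^3$. Apply $\lambda$ to the relation, and compare its first nonzero term with the later ones. This gives $X^{0.05}\le18H^5=18X^{0.025}$, which is false. Fix $Q$ satisfying (12).

Hypothesis (a) of Proposition 3.3 follows from (11). For (b), first note that
$$P^{-19}/Q\le|k\cdot\theta|\le P^{19}/Q.$$

Suppose $i\ge2100$. Since $P^i\le QP^{-51}$ or $P^i\ge QP^{50}$, (11) shows that $|l\cdot\theta_i|$ is either at least $P^{32}/Q$ or at most $P^{-31}/Q$. It is also at most $P^{19-2100}$. Hence
$$P^{-19}/(2Q)\le|b(k\cdot\theta+l\cdot\theta_i)|<1/2,$$
which proves (b) in this case.

Suppose $i<2100$, including $i=0$. Let $n_0$ be the integer nearest to $b(k\cdot\theta+l\cdot\theta_i)$. Then $b\,l\cdot\theta_i-n_0=\lambda(v)$ for some $|v|\le H$. Also $P^{-19}/Q\le|b\,k\cdot\theta|\le P^{2019}/Q$. By (12),
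$$|b\,k\cdot\theta+\lambda(v)|\ge P^{-19}/(2Q)\ge X^{-1/3},$$
so (b) holds again.

**Step 6: the Gowers norm.** Let $q,q'$ be the denominators associated with $Q$. Take $\nu$ from Lemma 4.2 and set $u=(q\nu\alpha,q'\nu\alpha)$. Translation by $u$ multiplies the $k$-th term of $\Gamma_S$ by $e(k\nu\alpha)$. Let
$$S'=\{k\in\Sigma:\ QP^{-3}<|k|<QP^3\}.$$
For $k\in\Sigma\setminus S'$ we have
$$\|k\nu\alpha\|\le\min(|k|\|\nu\alpha\|,|\nu|\|k\alpha\|)\le1/P.\tag{13}$$
Put $\Delta(z)=\Gamma_{S'}(z+u')-\Gamma_{S'}(z+u)$ and $G_{u,u'}(z)=e(\xi\Delta(z_Q+z))$. This function is $P^5$-Lipschitz. By (13), it is within $O(B^2/P)$ of $G(\cdot+u)\overline{G(\cdot+u')}$.

The circle $\{(qy,q'y):y\in\mathbb T\}$ meets each vertical circle of $\mathbb T^2$ in $q$ equally spaced points. Therefore
$$\|G_{u,u'}\|_{U^s(\mathbb T^2)}^{2^s}=\|e(\xi\Delta(qy,q'y))\|_{U^s(\mathbb T)}^{2^s}+O(P^5/q).$$
By (13),
$$\Delta(qy,q'y)=g^*(y+\nu'\alpha)-g^*(y+\nu\alpha)+O(B^2/P).$$
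By Step 1, this is within $O(P^{-1/3})$ in $L^1$ of $S_{\nu'-\nu}f(y+\nu\alpha)$ plus a constant. Consequently
$$\Theta\ll\mathbb E\,\mathcal U_\xi(\nu-\nu')+P^{-1/3}\ll B^{-10/c_0}.$$
Proposition 3.3 now bounds (10) by $O(B^3X(\log X)^3B^{-10})=O(X/B^6)$. This proves (9). ∎

## 6. Low frequencies

To finish the proof of Theorem 2.1, we evaluate the contribution of $\chi_0$. Put
$$M(t)=\sum_n\Lambda(n)L^{-1}(1+|n-t|/L)^{-3}.$$
By (7), $|\Lambda_{\chi_0}|+L|\Lambda_{\chi_0}'|\ll M$. Moreover, $M\ll\log X$ on $[0,X]$, $\int_0^XM\ll X$, and $M(t)\asymp M(t')$ when $|t-t'|\le L$.

Let $\ell=\lfloor L^{1/2}\rfloor$, $R=(\log X)^3$ and $\delta_N=|f-f_R|(x+N\alpha)$. Applying (2) to $|f_*-f_R|$ gives
$$\sum_{N<m}\delta_N\ll X(\log X)^{-2}.$$
Split $[0,m)$ into blocks $[N,N+\ell)$ and one incomplete block. Since $\operatorname{Var}f_R\ll\ell^{1/2}$, (2) gives
$$t_{N+\ell}-t_N=(\tau+o(1))\ell+O\Big(\sum_{N\le j<N+\ell}\delta_j\Big).$$
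Call a complete block *good* if the last sum is at most 1. The other blocks contain $O(\ell X(\log X)^{-2})=o(X/\log X)$ indices in total, and their total duration obeys the same bound.

On a good block, $\Lambda_{\chi_0}$ varies by $O(M(t_N)\ell/L)$, and the average of $\phi(x+j\alpha)$ is $\int\phi+o(1)$. Thus
$$\sum_{N\le j<N+\ell}\phi(x+j\alpha)\Lambda_{\chi_0}(t_j)=\frac{\int\phi}{\tau}\int_{t_N}^{t_{N+\ell}}\Lambda_{\chi_0}+o\Big(\int_{t_N}^{t_{N+\ell}}M\Big).$$
Summing over all blocks, the contribution of $\chi_0$ is
$$\frac{\int\phi}{\tau}\int_{t_0}^{t_m}\Lambda_{\chi_0}+o(X).$$
By (7) and the prime number theorem, the last integral is $(t_m-t_0)\int\chi+o(X)$. Together with Proposition 5.1, this proves (3). ∎

## 7. Verification of the hypotheses

**Proposition 7.1.** *Let $\alpha\in\mathcal D$. Conditions (R) and (N) hold in the following cases.*

(i) *$f>0$ is smooth off a nonempty finite set $Z$, and $f''\asymp\rho^{-2}$ near $Z$. Here $\gamma=0$ and $\xi_0$ is arbitrary.*

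(ii) *$f=1_{[0,\beta)}$, for almost every $\beta\in(0,1)$. Here $Z=\emptyset$, $\gamma=0$ and $\xi_0=2/3$.*

(iii) *$f$ is the return time of a Kochergin flow of exponent $\gamma$. Here $Z=\{0\}$ and $\xi_0$ is arbitrary.*

*Proof.* For (R), take $f_R=f$ in case (ii). In the other cases, $f$ is monotone on each side of each singular point, and $f\ll\rho^{-\gamma}\log(1/\rho)$ nearby. So $f_R=\min(f,CR^\gamma\log R)$ works.

For (N), put
$$\Psi_h(y)=\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}S_Nf(y+\omega\cdot h),\qquad\text{so that}\quad\mathcal U_\xi(N)=\iint e(\xi\Psi_h(y))\,dy\,dh.$$
Let $Z'=\{0,\beta\}$ in case (ii), and $Z'=Z$ otherwise. Let $Z_N=\{z-i\alpha:z\in Z',\ 0\le i<N\}$, and let $\rho_N$ be the distance to $Z_N$.

**A reduction for (i) and (ii).** Let $N=q$ be a large denominator. We have
$$1-\mathcal U_\xi(q)\ge8\iint\|\xi\Psi_h(y)\|^2\,dy\,dh.$$
Fix $z_0\in Z'$. The points $y_i=z_0-i\alpha$, $0\le i<q$, are $1/(2q)$-separated. Put $c_1=2^{-s-3}/|Z'|$. Call $(i,h)$ *clear* if $\rho_q(y_i+\omega\cdot h)\ge2c_1/q$ for all $\omega\ne0$. By the union bound, for each $i$ this holds for a set of $h$ of measure at least $1/2$. So it suffices to prove, for clear pairs, that
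$$\int_{|y-y_i|<c_1/q}\|\xi\Psi_h(y)\|^2\,dy\gg\xi^2/q.\tag{14}$$

**Case (i).** The separation of orbit points gives
$$c\rho_q^{-2}-Cq\le S_qf''\le C(\rho_q^{-2}+q^2).$$
For $0<\eta<c_1$, the interval $[y_i,y_i+\eta/q]$ contains at most $|Z|$ points of $Z_q$. It therefore contains an interval $K$ of length $\eta/(3|Z|q)$ on which $\eta/(3|Z|q)\le\rho_q\le\eta/q$.

On $K$, the terms of $\Psi_h''$ with $\omega\ne0$ are $O(q^2)$, independently of $\eta$. Fixing $\eta$ small enough gives $\Psi_h''\asymp q^2$ on $K$. Let $v=c_2/q$, with $c_2$ a small constant. For $y$ in the left half of $K$,
$$|\xi|\ll\big|\xi\big(\Psi_h(y+2v)-2\Psi_h(y+v)+\Psi_h(y)\big)\big|\le1/2.$$
So $\|\xi\Psi_h\|\gg|\xi|$ at one of these three points. Integrating in $y$ proves (14) for every large denominator.

**Case (ii).** Call $q$ *admissible* if $\|\beta-j\alpha\|\ge1/(100q)$ for all $|j|<q$. For such $q$, on the interval in (14), $\Psi_h$ is constant on each side of $y_i$ and jumps by $\pm1$ at $y_i$. On one side, $\|\xi\Psi_h\|\ge\|\xi\|/2\ge|\xi|/4$. This proves (14).

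It remains to find admissible denominators. The set of $\beta$ for which $q$ is not admissible is covered by $2q$ intervals of length $1/(50q)$. If $q'\ge50q$ is another denominator, each of these meets at most $7q'/(50q)$ of the corresponding intervals for $q'$. So $n$ given denominators with successive ratios at least 50 are all inadmissible on a set of measure at most $(7/50)^n$.

The window $[2^j,2^j\exp(j^{1/4})]$ contains $n\gg j^{1/4}/\log j$ such denominators. By Borel–Cantelli, for almost every $\beta$ all but finitely many of these windows contain an admissible denominator. This implies (N).

**Case (iii).** Put $\eta=N^{-\gamma/(4s+4)}$ and $\delta=\eta/N$. Let $\sigma$ be the uniform probability measure on $[0,\delta]$. Apply $|\int V|^2\le\|V*\sigma\|_2^2$ to one variable $h_i$ at a time. This gives
$$\mathcal U_\xi(N)\le\mathbb E_h\int e(\xi\Psi_h(y))\,dy,$$
where the $h_i$ are now independent, with triangular density on $[-\delta,\delta]$.

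Outside an event of probability $O(\eta)$, we have $\rho_N(y)>s\delta$ and $|h_2|,\dots,|h_s|\ge\eta\delta$. The mean value theorem then gives
$$\partial_{h_1}^2\Psi_h(y)=\pm h_2\cdots h_s\,S_Nf^{(s+1)}(y')$$
for some $y'$. Since $s+1$ is even and $\rho_N\ll(\log N)^A/N$ everywhere,
$$S_Nf^{(s+1)}\ge c\rho_N^{-s-1-\gamma}-CN\gg N^{s+1+\gamma}(\log N)^{-O(1)}.$$
Hence $\delta^2|\xi\,\partial_{h_1}^2\Psi_h|\gg\eta^{2s}N^\gamma(\log N)^{-O(1)}\gg N^{\gamma/2}$. The second derivative test bounds the average over $h_1$ by $O(N^{-\gamma/4})$. Thus $\mathcal U_\xi(N)\ll\eta$. ∎

## 8. Proofs of Theorems A–D

The special flow over the rotation by $\alpha$, under the roof $f$, preserves $\mu=\tau^{-1}dy\,dt$. Put $\Omega=\{(y,t):y\notin Z,\ 0<t<f(y)\}$.

**Lemma 8.1.** *Let $f$ be continuous off $Z$, with $\inf f>0$, and suppose Theorem 2.1 applies for every $\xi_0$. Let $\psi$ be bounded, and continuous on $\Omega$. If $T_{t_0}z=(x,0)$ begins a regular segment, then both*
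$$\sum_{t_0\le n<t_m}\Lambda(n)\psi(T_nz)\qquad\text{and}\qquad\int_{t_0}^{t_m}\psi(T_tz)\,dt$$
*equal $(t_m-t_0)\int\psi\,d\mu+o(X)$, uniformly over such segments.*

*Proof.* The indicator of a bounded interval can be squeezed between real functions $\chi^\pm$ with $\hat\chi^\pm\in C_c^\infty$ and $\int(\chi^+-\chi^-)$ arbitrarily small. To see this, take smooth compactly supported upper and lower approximations, and approximate them in the Schwartz topology by band-limited functions. Correct each error $E$ by adding or subtracting $\sum_j(\sup_{[j,j+1]}|E|)\,b(t-j)$, where $b\ge1_{[0,1]}$ is a fixed band-limited Schwartz function.

Squeeze the indicator of an arc between nonnegative Lipschitz functions as well. Since $\Lambda\ge0$, formula (3) extends to the case where $\phi$ and $\chi$ are these indicators. This is the assertion about the sum when $\psi$ is the indicator of a rectangle in $\Omega$. The assertion about the integral follows in that case from (2).

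Finitely many small disjoint rectangles cover all but an arbitrarily small part of $\mu$. The total weight in both expressions is $t_m-t_0+o(X)$. The general case follows by approximation. ∎

### Theorems A and C

We use the standard description of an Arnold flow ([Ar]; see also [KS, KLU]). There is a closed transversal whose return map is a rotation by a number $GL_2(\mathbb Z)$-equivalent to the frequency. The return time $f$ is bounded below and has finitely many two-sided logarithmic singularities, as in Proposition 7.1(i). The orbits that cross the transversal infinitely often in both directions are dense in $\mathcal E$. Every orbit outside $\mathcal E$ is fixed, periodic or a saddle connection.

Call the time interval between two successive crossings a *passage*. A long passage follows a finite chain of separatrices. So, for each $\varepsilon>0$, every passage splits into a bounded number of intervals, each of which either has length $O_\varepsilon(1)$ or is spent within $\varepsilon$ of one fixed point. The same holds for Kochergin flows.

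The prime number theorem gives $\sum_{n\in I}\Lambda(n)=|I|+o(X)$, uniformly over intervals $I\subset[0,X]$. It follows that
$$\sum_{n\in I}\Lambda(n)\psi(T_nz)-\int_I\psi(T_tz)\,dt=o(X),\tag{15}$$
uniformly when $I\subset[0,X]$ lies in a single passage.

Suppose the orbit of $z$ crosses the transversal infinitely often in both directions. It makes at most $X'=CX$ crossings during $[0,X]$, for a constant $C\ge1$. By the Diophantine condition, at most $|Z|$ of them lie within $X'^{-2}$ of $Z$. So $[0,X]$ splits into at most $|Z|+2$ pieces of passages and at most $|Z|+1$ regular segments with parameter $X'$.

Apply (15) to the former, and Lemma 8.1 with Proposition 7.1 to the latter. Higher prime powers are negligible, so (1) holds uniformly for these $z$. For fixed $X$ both averages are continuous in $z$. Hence (1) holds uniformly on the closure of this set of points. That closure is $\mathcal E$ for an Arnold flow and $\mathbb T^2$ for a Kochergin flow. On a saddle connection, both averages tend to the value of $\psi$ at the terminal saddle.

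For the last assertion of Theorem A, suppose the forward orbit crosses at the points $x+N\alpha\notin Z$, with $\rho(x+N\alpha)\ge e^{-\sqrt N}$ for all large $N$. Then every passage meeting $[0,X]$ has length $o(X)$, and Lemma 8.1 gives $\mathcal P_X\psi(z)\to\int\psi\,d\mu$. The remaining $x$ form a set of Hausdorff dimension zero. Their orbits, together with the saddles and separatrices, form a set of dimension one. ∎

### Theorem B

Let $f(y)=1-\log y-2\log(1-y)$ on $(0,1)$. Khanin and Sinai [KS] proved that the special flow under such an asymmetric logarithmic roof is mixing for almost every $\alpha$. Fix such an $\alpha\in\mathcal D$. We replace $f$ by a continuous cohomologous roof, using a quantitative form of a classical averaging construction.

For $j\ge0$ put
$$h_j=\min(f,j+1)-\min(f,j),\qquad m_j=\lceil e^{j/4}\rceil,\qquad\tilde h_j=S_{m_j}h_j/m_j.$$
Then $f=\sum h_j$ and $h_0=1$. Each $h_j$ is $O(e^j)$-Lipschitz on $\mathbb T$, with $\operatorname{Var}h_j\le2$ and $\|h_j\|_1\ll e^{-j/2}$. By (2), $\sup\tilde h_j\ll e^{-j/5}$. Therefore $\tilde f=\sum\tilde h_j\ge1$ is Hölder continuous. Its partial sums over $j\le C\log R$ verify (R), with $Z=\emptyset$ and $\gamma=0$.

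Let $v_j=m_j^{-1}\sum_{i<m_j}S_ih_j$. Then
$$\tilde h_j-h_j=v_j(\cdot+\alpha)-v_j,\qquad\|v_j\|_1\ll e^{-j/4},\qquad\operatorname{Var}v_j\le2m_j.$$
So $\tilde f-f=v(\cdot+\alpha)-v$ with $v=\sum v_j\in L^1$. The two special flows are measurably isomorphic, and hence the flow under $\tilde f$ is mixing. For a denominator $q$,
$$\|S_q\tilde f-S_qf\|_1=\|v(\cdot+q\alpha)-v\|_1\ll\sum_j\min(m_j/q,e^{-j/4})\ll q^{-1/2}.$$
This is $o(\xi^2)$ when $|\xi|\ge1/\log q$. So $\tilde f$ inherits (N) from $f$, for every $\xi_0$.

The special flow under $\tilde f$ is a continuous flow on a two-torus. Since $Z=\emptyset$, Lemma 8.1 applies to every orbit after removing two intervals of bounded length. Thus its time-one map satisfies $\mathcal P_X\psi\to\int\psi\,d\mu$ uniformly. Integrating against any invariant probability measure shows that this measure is $\mu$. As $\mu$ has full support, the map is also minimal. ∎

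### Theorem D

Two of the three irreducible permutations give rotations, for which Vinogradov's theorem applies. An exchange with permutation $(3\,2\,1)$ and lengths $\lambda_1,\lambda_2,\lambda_3$ is, after rescaling, the first return map $T$ to $[0,\beta)$ of the rotation by $\alpha$, where
$$\alpha=\frac{\lambda_2+\lambda_3}{1+\lambda_2},\qquad\beta=\frac1{1+\lambda_2}.$$
This change of parameters is a diffeomorphism onto its image. So for almost every exchange, Proposition 7.1(ii) applies to $f=1_{[0,\beta)}$.

Choose $\hat\chi\in C_c^\infty(-2/3,2/3)$ with $\sum_j\hat\chi(\xi+j)=1$. Then $\int\chi=1$ and $\chi(n)=1_{n=0}$ for integers $n$. Take $x\in[0,\beta)$ and $t_0=0$. As $N<m$ runs through the indices with $x+N\alpha\in[0,\beta)$, the integer $t_N$ runs through $0,\dots,t_m-1$, and $x+N\alpha=T^{t_N}x$. For Lipschitz $\phi$ supported in $(0,\beta)$, formula (3) with $X=m$ therefore reads
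$$\sum_{1\le n<t_m}\Lambda(n)\phi(T^nx)=\frac{t_m}{\beta}\int\phi+o(m).$$
Every positive integer is some $t_m$, and $t_m\sim\beta m$ uniformly in $x$. The total weight is $t_m+o(m)$, so the formula extends to every $\phi\in C([0,\beta])$ by approximation. ∎

## References

[Ar] V. I. Arnold, *Topological and ergodic properties of closed 1-forms with incommensurable periods*, Funct. Anal. Appl. 25 (1991).

[Bo1] J. Bourgain, *An approach to pointwise ergodic theorems*, Lecture Notes in Math. 1317 (1988).

[Bo2] J. Bourgain, *On the correlation of the Moebius function with rank-one systems*, J. Anal. Math. 120 (2013).

[CE] J. Chaika, A. Eskin, *Möbius disjointness for interval exchange transformations on three intervals*, J. Mod. Dyn. 14 (2019).

[DMS] M. Drmota, C. Müllner, L. Spiegelhofer, *Primes as sums of Fibonacci numbers*, arXiv:2109.04068.

[FKR] G. Forni, A. Kanigowski, M. Radziwiłł, *Horocycle flows at product of two primes*, arXiv:2409.16687.

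[FM] S. Ferenczi, C. Mauduit, *On Sarnak's conjecture and Veech's question for interval exchanges*, J. Anal. Math. 134 (2018).

[GT] B. Green, T. Tao, *The Möbius function is strongly orthogonal to nilsequences*, Ann. of Math. 175 (2012).

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[Ka] A. Kanigowski, *Prime orbits for some smooth flows on $\mathbb T^2$*, arXiv:2005.09403.

[KLR] A. Kanigowski, M. Lemańczyk, M. Radziwiłł, *Prime number theorem for analytic skew products*, arXiv:2004.01125.

[KLU] A. Kanigowski, M. Lemańczyk, C. Ulcigrai, *On disjointness properties of some parabolic flows*, arXiv:1810.11576.

[Ko] A. V. Kochergin, *Mixing in special flows over a shifting of segments and in smooth flows on surfaces*, Mat. Sb. 96 (1975).

[KS] K. M. Khanin, Ya. G. Sinai, *Mixing for some classes of special flows over rotations of the circle*, Funct. Anal. Appl. 26 (1992).

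[MR] C. Mauduit, J. Rivat, *Prime numbers along Rudin–Shapiro sequences*, J. Eur. Math. Soc. 17 (2015).

[Mü] C. Müllner, *Automatic sequences fulfill the Sarnak conjecture*, Duke Math. J. 166 (2017).

[Sp] L. Spiegelhofer, *The level of distribution of the Thue–Morse sequence*, Compos. Math. 156 (2020).

[SU] P. Sarnak, A. Ubis, *The horocycle flow at prime times*, J. Math. Pures Appl. 103 (2015).

[Wi] M. Wierdl, *Pointwise ergodic theorem along the prime numbers*, Israel J. Math. 64, 315–336.
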